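\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\NN}{\mathbb N}
\newcommand{\QQ}{\mathbb Q}\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}\newcommand{\HH}{\mathcal H}
\newcommand{\FF}{\mathcal F}\newcommand{\K}{\mathrm K}
\newcommand{\End}{\operatorname{End}}\newcommand{\id}{\operatorname{id}}
\begin{document}

\title[Riesz groups and nuclear $C^*$-algebras]{Simple Riesz Groups and
Nuclear $C^*$-algebras of Real Rank Zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the range of the Elliott invariant for simple, separable,
unital, nuclear $C^*$-algebras of real rank zero and stable rank one.
Every countable simple Riesz group occurs as the ordered $\K_0$-group,
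whatever its perforation and torsion, and outside the cyclic case $\K_1$
is arbitrary. Torsion free groups are realized by approximately
subhomogeneous algebras.
\end{abstract}
\maketitle

\section{Introduction}

Range results for $C^*$-algebras of real rank zero have rested on two
axioms: Riesz interpolation and some form of unperforation. Together these
characterize the $\K_0$-groups of AF algebras, by the theorem of Effros,
Handelman, and Shen (\cite{ehs}). They reappear in Elliott's dimension
groups with torsion (\cite{ell}), in the work of Elliott and Gong
(\cite{eg}), and in the description by Eilers and Toms of the total
$\K$-theory of AD algebras (\cite{et}). Interpolation is forced by real
rank zero and stable rank one (\cite{zh1}). Whether weak unperforation is
also forced in the simple case was long unknown. An, Gong, and Liu have now
shown that it is not, by constructing a simple approximately subhomogeneous
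(ASH) algebra with these ranks in which $[1]=2x$ for a non-positive class
$x$ (\cite{agl}).

This leaves the range problem: which ordered groups occur? We show that
interpolation is the only restriction, even for nuclear algebras.

\medskip\noindent
\emph{Let $G$ be a countable, non-cyclic, simple Riesz group with order
unit $u$, and let $G_1$ be a countable abelian group. There is a simple,
separable, unital, nuclear $C^*$-algebra $A$ of real rank zero and stable
rank one, satisfying the UCT, with}
\[
(\K_0(A),\K_0(A)^+,[1],\K_1(A))\cong(G,G^+,u,G_1).
\]
\emph{If $G$ is torsion free, $A$ may be taken to be ASH.}
\medskip

These are Theorems \ref{ash} and \ref{main}. The traces of such an algebra
are the states on its $\K_0$-group, so this accounts for the whole Elliott
invariant. For weakly unperforated $G$ the result is contained in
\cite{eg}. Perforation in simple $C^*$-algebras was discovered by Villadsen
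(\cite{vil}), and particular perforated orders on subgroups of $\QQ$, all
without interpolation, were realized in \cite{ev} and \cite{toms}.

We treat torsion free groups first. We construct subhomogeneous algebras
with positive maps from their $\K_0$-groups to $G$, adjoining one partial
isometry at a time in the spirit of Bergman's universal constructions
(\cite{berg}). No class may become positive unless it is positive in $G$.
To ensure this we refine Villadsen's Chern class obstruction, using the
index of Fadell and Husseini (\cite{fh}) to record the fixed
representations contained in a continuous family. The refined obstruction
survives each adjunction (Section \ref{adj}). As in \cite{agl}, real rank
zero is obtained at a bounded cost while the obstruction grows. The new
projections must be given values in $G$. For this we show that simple Riesz
groups solve all consistent finite systems of strict linear inequalities,
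starting from the lemma of Tarski used in \cite{et}. Torsion is introduced
afterwards, by making pairs of pure states equivalent.

As an application we realize the perforated Riesz groups of rank one which
go back to R\o rdam and Pardo, answering a question of Ortus, Pardo, and
Perera (\cite{opp}). We obtain continuum many simple ASH algebras of real
rank zero and stable rank one whose $\mathcal Z$-stabilization is the CAR
algebra.

\section{Building blocks}

Until Section \ref{gen}, a \emph{representation} $\psi$ is unital and acts
on a finite-dimensional space $\HH_\psi$. We write $\psi(b)\in\ZZ$ for the
rank in $\psi$ of a $\K_0$-class $b$. Fix a countable abelian group $G_1$,
and a separable unital commutative $C^*$-algebra $E$ with
$\K_0(E)=\ZZ[1]$ and $\K_1(E)=G_1$ (see \cite[\S23.10]{bl}).

\begin{defn}
A \emph{building block} is a separable unital subhomogeneous $C^*$-algebra
$A$ such that
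\begin{enumerate}[(i)]
\item $\K_0(A)$ is free of finite rank, and the rank functions of
representations generate the group $\operatorname{Hom}(\K_0(A),\ZZ)$;
\item some $*$-homomorphism $A\to M_l(E)$ is an isomorphism on $\K_1$.
\end{enumerate}
\end{defn}

The algebra $E$ is a building block. If $A$ is one, so are $M_l(A)$ and
$A\oplus\CC$.

Call $\alpha:A\to M_l(D)$ \emph{virtually finite} if
$\alpha\oplus\sigma_-$ is homotopic to $\sigma_+$ in some matrix algebra
over $D$, where $\sigma_\pm$ are $*$-homomorphisms with finite-dimensional
range. This property is preserved by homotopy, by direct sums, and by
composition on either side with any $*$-homomorphism. If $\alpha\oplus\beta$
and $\beta$ have it, so does $\alpha$.

The next construction is a generalized mapping torus, cf.\ \cite{ev}.

\begin{lem}\label{torus}
Let $\beta:B\to D$ be unital and virtually finite, with $D$ separable and
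subhomogeneous. Let $\kappa:B\to M_l(E)$ and finitely many representations
of $B$ be given. There are a building block $A'$, a map $\phi:B\to A'$, a
finite-dimensional algebra $F'$, and a unital virtually finite map
$\alpha'=(\alpha_1,\alpha_2):A'\to D\oplus F'$ such that
\begin{enumerate}[(i)]
\item $\alpha_2$ is an isomorphism on $\K_0$;
\item $\alpha_1\phi=\beta$, and each given representation is the composite
of $\alpha_2\phi$ with a representation of $F'$;
\item $\kappa=\kappa'\phi$ for a map $\kappa'$ which is an isomorphism on
$\K_1$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose a homotopy from $\beta\oplus\sigma_-$ to $\sigma_+$ in $M_n(D)$.
Let $F$ be a finite-dimensional quotient of $B$ through which $\sigma_\pm$
and the given representations factor. The homotopy maps $B$ into
\[
\{(d,c,f)\in D\oplus F\oplus C([0,1],M_n(D)):
f(0)=d\oplus\sigma_-(c),\ f(1)=\sigma_+(c)\}.
\]
This algebra surjects onto $F$. The kernel is the mapping cone of the
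corner embedding $D\to M_n(D)$, so it has trivial $\K$-theory. The image of
$1_B$ is full; let $A''$ be its corner. Then $A''\to F$ is an isomorphism on
$\K_*$, and the coordinate $f$ shows that $A''\to D$ is virtually finite.
Put $A'=A''\oplus M_l(E)$ and $F'=F\oplus M_l$. On the second summand use
$\kappa$ for $\phi$, and a character of $E$ for $\alpha_2$.
\end{proof}

\section{$\K$-theory with Holes}

In this section we set up the obstruction to positivity. Base spaces are
compact, connected, and metrizable. Bundles are Hermitian, and cohomology
is rational \v Cech cohomology. For $z\in\K^0(Y)$ of rank $r$, put
\[
P_z(t)=\sum_j c_j(z)t^{r-j}\in H^*(Y)[t,t^{-1}].
\]
Then $P_{z+z'}=P_zP_{z'}$. For a bundle $V$, the polynomial $P_V$ is the
equivariant Euler class for the scalar action of $\TT$.

A \emph{linear space} over $Y$ is a closed subset $L$ of a bundle which
meets each fibre in a subspace. Its dimension may jump. Write $DL$ and $SL$
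for its unit ball and sphere, and set
\begin{gather*}
I(L)=\ker\big(H^*(Y)[t]\to H^*_\TT(SL)\big),\\
\nu(z,L)=\min\{l\in\ZZ: t^lP_z\in I(L)\}.
\end{gather*}
The ideal $I(L)$ is the index of \cite{fh}. It contains a power of $t$,
since $L$ lies in a trivial bundle, so $\nu(z,L)$ is finite. Write
$L\preceq L'$ if there is a continuous fibrewise linear injection
$L\to L'$.

\begin{lem}\label{nu}
\begin{enumerate}[(i)]
\item If $L\preceq L'$, then $\nu(z,L)\le\nu(z,L')$.
\item $\nu(z+z',L\oplus L')\le\nu(z,L)+\nu(z',L')$, with equality for
external sums over $Y\times Y'$.
\item $\nu(z+[V],L\oplus V)=\nu(z,L)$ for a bundle $V$, and
$\nu(z+n,L)=\nu(z,L)-n$.
\item If $V\preceq L'\oplus\CC^n$ for a bundle $V$, then
$\nu(z+[V],L\oplus L')\ge\nu(z,L)-n$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (i) is naturality. The ideal $I(L)$ is the image of
$\mathcal M=H^*_\TT(DL,SL)$. So cup products give the inequality in (ii),
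and the Thom isomorphism gives (iii). Part (iv) follows from (i) and (iii).

For external sums, note that the kernel of $\mathcal M\to I(L)$ is the
$t$-torsion, as $\TT$ acts freely off the zero section. Hence
$\mu\in\mathcal M$ maps outside $tI(L)$ precisely when
$t^l\mu\notin t^{l+1}\mathcal M$ for all $l$. By the Gysin sequence, the
$t^l\mathcal M$ form the filtration of the spectral sequence of the Borel
fibration. The condition therefore says that the permanent cycle defined by
$\mu$ is non-zero on every page after $t$ is inverted. The localized pages
are vector spaces over the graded field $\QQ[t,t^{-1}]$, so the K\"unneth
isomorphism on the second page persists to all pages. Thus the condition
passes to cross products. Apply this to lifts of $t^{\nu(z,L)}P_z$ and
$t^{\nu(z',L')}P_{z'}$.
\end{proof}

\begin{defn}
A \emph{family} $\omega$ for a unital $C^*$-algebra $A$ consists of a unital
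$*$-homomorphism $\pi:A\to\End(V)$, where $V$ is a bundle over some $Y$, and
finitely many \emph{holes} $(\psi_j,W_j,s_j)$. Here $\psi_j$, the
\emph{type} of the hole, is a representation, $W_j$ is a bundle, and
$s_j:\HH_{\psi_j}\otimes W_j\to V$ is a bundle map intertwining
$\psi_j\otimes1$ and $\pi$. We require
\[
s_i^*s_j=0\quad(i\ne j),\qquad s_j^*s_j=1\otimes d_j,\quad 0\le d_j\le1 .
\]
If $b\in\K_0(A)$ and all $\psi_j(b)\ge0$, put
\[
L_b=\bigoplus_j\ker(1-d_j)^{\oplus\psi_j(b)},\qquad
\nu_\omega(b)=\nu(\pi_*b,L_b).
\]
We say that $\omega$ \emph{obstructs} $b$ if $\nu_\omega(b)$ is defined and
positive, and that $b$ is \emph{obstructed} if some family obstructs it.
\end{defn}

\begin{lem}\label{monoid}
The unobstructed classes have non-negative rank in every representation,
and form a monoid containing $\K_0(A)^+$.
\end{lem}
\begin{proof}
A representation $\chi$ is a family over a point, without holes, and
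$\nu_\chi(b)=-\chi(b)$. This proves the first claim, and closure under
addition then follows from Lemma \ref{nu}(ii). If $b=[p]$, the $s_j$ embed
$L_b$ in the range of $\pi(p)$, so $\nu_\omega(b)\le0$.
\end{proof}

Families can be pulled back, tensored with line bundles, and added
externally. External addition adds the numbers $\nu_\omega(b)$. A
superscript $(N)$ denotes the external sum of $N$ copies, the copies of
each hole being merged into one. Every family is also a family for the
separable subhomogeneous algebra
\[
D_\omega=\Big\{(y,(c_j))\in\End(V)\oplus\bigoplus_j\End(\HH_{\psi_j}):
\begin{array}{l}ys_j=s_j(c_j\otimes1),\\ y^*s_j=s_j(c_j^*\otimes1)\end{array}\Big\},
\]
into which $A$ maps.

For self-adjoint $J$, write $\{J\ge1\}$ and the like for fibrewise spectral
subspaces. The following lemma uses the triangular model of Liv\v sic
(\cite{liv}); compare \cite[\S3]{agl}. The point is that $n$ does not depend
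on $N$.

\begin{lem}\label{tri}
Let $a$ be a self-adjoint endomorphism of a subbundle $W$ of $\CC^n$, let
$\delta>0$, and let $N\ge1$. There are a self-adjoint $J\in\End(W^{(N)})$, a
constant $K\ge1/\delta$, and a bundle map $\gamma:W^{(N)}\to\CC^n$ such that
$J=Ka^{(N)}$ on $\{|a^{(N)}|\ge\delta\}$ and $\gamma$ is injective on
$\{|J|\le1\}$.
\end{lem}
\begin{proof}
Let $a_i$ act on the $i$th summand $W_i$. Put
$\gamma_i=(\delta-|a_i|)_+:W_i\to\CC^n$ and
$\gamma=(\gamma_1,\dots,\gamma_N)$. Let $J_0$ be the self-adjoint matrix with
diagonal entries $a_i$ and entries $\sqrt{-1}\,\gamma_i^*\gamma_j$ for $i<j$.
Then $J_0+\sqrt{-1}\,\gamma^*\gamma$ is triangular with invertible diagonal.
By compactness, $|J_0\xi|+|\gamma\xi|\ge c|\xi|$ for some $c>0$. Take
$J=KJ_0$ with $K>\max(1/c,1/\delta)$.
\end{proof}

Let $f$ be the function which is $0$ on $(-\infty,\frac12]$, is $1$ on
$[1,\infty)$, and is linear in between. A family is \emph{sharp of width $n$}
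if $s_j=\tilde s_j(1\otimes f(J_j))$, where $J_j=J_j^*$ and
\begin{itemize}
\item the $\tilde s_j$ are contractive intertwiners with orthogonal ranges,
and $\tilde s_j$ is isometric on $\HH_{\psi_j}\otimes\{J_j\ge0\}$;
\item some $\gamma_j:W_j\to\CC^n$ is injective on $\{|J_j|\le1\}$.
\end{itemize}
In this case $\ker(1-d_j)=\{J_j\ge1\}$. For any $J$ and $\gamma$ on $W$ as in
the second condition, the map $((J-1)_+,(-J-1)_+,\gamma)$ gives
\begin{equation}\label{split}
W\preceq\{J\ge1\}\oplus\{J\le-1\}\oplus\CC^n .
\end{equation}

\begin{lem}\label{sharp}
Let $b$ be obstructed by a family with hole types $\psi_1,\dots,\psi_m$.
\begin{enumerate}[(i)]
\item For some $n$, there are sharp families of width $n$, with $m$ holes of
these types, for which $\nu(b)$ is arbitrarily large.
\item If $\chi$ is a representation with $\chi(b)\ge0$, then $b$ is
obstructed by a family whose hole types are among $\chi$ and the
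$\psi_j\oplus\chi$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Embed all $W_j$ in $\CC^n$ and apply Lemma \ref{tri} to $d_j-\frac12$ with
$\delta=\frac14$. Writing $d=d_j^{(N)}$, we have
$\{J_j\ge0\}\subset\{d\ge\frac14\}$ and $\ker(1-d)\subset\{J_j\ge1\}$. The maps
$\tilde s_j=s_j^{(N)}(1\otimes\max(d,\frac14)^{-1/2})$ thus define a sharp
family with $\nu(b)\ge N$.

(ii) Take a family as in (i), and add the summands $\HH_\chi\otimes W_j$ to
$V$. Replace the $j$th hole by the two holes
\[
\big(\psi_j\oplus\chi,\,W_j,\,s_j\oplus(1\otimes f(J_j))\big),\qquad
\big(\chi,\,W_j,\,1\otimes f(-J_j)\big).
\]
By \eqref{split} and Lemma \ref{nu}(iv), $\nu(b)$ drops by at most
$mn\chi(b)$.
\end{proof}

\section{Decomposition Lemmas}

In this section $G$ is a non-cyclic simple Riesz group. That is, $G$ is
directed, has interpolation, and each $w>0$ is an order unit, where $w>0$
means $w\in G^+\setminus\{0\}$. By Riesz decomposition, any two such elements
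have a common lower bound $>0$, and a minimal one would generate $G$.
Hence, given $w_1,\dots,w_r>0$ and $n$, there is $w>0$ with $nw<w_i$ for all
$i$. It follows that interpolation holds for strict inequalities.

\begin{lem}[Tarski; see {\cite[Lemma 1.9]{weh}}]
If $w\ge0$ and $0\le x\le nw$, there are $w_0,\dots,w_n\ge0$ with
$w=\sum w_i$ and $x=\sum iw_i$.
\end{lem}

\begin{lem}[Cf.\ Zhang \cite{zh2}]\label{half}
If $x\ge0$ and $w>0$, then $x=2y+r$ with $y\ge0$ and $0\le r\le w$.
\end{lem}
\begin{proof}
In Tarski's lemma take $y=\sum\lfloor i/2\rfloor w_i$.
\end{proof}

By Dickson's lemma, a finitely generated subsemigroup of $\ZZ^n$ meets each
subgroup in a finitely generated semigroup, and its cofinite subsemigroups
are finitely generated.

\begin{prop}\label{extend}
Let $\Lambda$ be a direct summand of $\Lambda'\cong\ZZ^n$, and let
$M\subset\Lambda'$ be a finitely generated subsemigroup. A homomorphism
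$\theta:\Lambda\to G$ with $\theta>0$ on $M\cap\Lambda$ extends to $\Lambda'$
with $\theta>0$ on $M$.
\end{prop}
\begin{proof}
By induction we may assume $\Lambda'=\Lambda\oplus\ZZ e$. Put
$\Lambda_N=\Lambda\oplus\ZZ Ne$, and call an extension to $\Lambda_N$
\emph{good} if it is $>0$ on $M\cap\Lambda_N$. We show that good extensions
exist for all large $N$, and that existence for $2N$ implies existence for
$N$. Starting from a large power of $2$ then finishes the proof.

Let $m_1,\dots,m_r$ generate $M$, and let $d\ge1$ be a common multiple of
their non-zero $e$-coordinates. The generators outside $\Lambda$ have
positive multiples of the form $x_i+de$ or $y_j-de$. Since
$x_i+y_j\in M\cap\Lambda$, we can choose $z$ with
$-\theta(x_i)<z<\theta(y_j)$ for all $i,j$. Let $\theta_0$ be the extension
with $\theta_0(de)=z$. There is $w>0$ with $\theta_0(dm_i)\ge w$ for all $i$.

Write $N=dq+p$ with $0\le p<d$, and send $Ne$ to $qz$. Let
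$m=\lambda+kNe\in M$ with $k\ne0$. Write $m=\sum q_idm_i+\rho$, where
$q_i\ge0$ and $\rho$ lies in the finite set $\{\sum r_im_i:0\le r_i<d\}$.
Comparing $e$-coordinates gives $\sum q_i\ge|k|N/d^2-r$. The image of $m$ is
\[
\theta_0(m-kpe)=\sum q_i\theta_0(dm_i)+\theta_0(\rho-kpe)
\ge\Big(\sum q_i-K|k|\Big)w,
\]
with an integer $K$ independent of $m$ and $N$, because $w$ is an order
unit. So this extension is good for large $N$.

For the second claim we may take $N=1$. Let $\theta$ be good on $\Lambda_2$
and put $v=\theta(2e)$. Write the generators outside $\Lambda_2$ as
$\mu_i+e$. Then $\theta(\mu_i)+\theta(\mu_j)+v>0$ for all $i,j$.
Interpolating twice, choose $z$ and then $x$ with
\[
-\theta(\mu_i)<z<v+\theta(\mu_j),\qquad -\theta(\mu_i)<x<z,\ v-z .
\]
Given $w>0$, Lemma \ref{half} gives $v-2x=2y+r$ with $y\ge0$ and
$0\le r\le w$. Extend $\theta|_\Lambda$ by $\theta'(e)=x+y$. On each element of
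$\Lambda_2$, the map $\theta'$ differs from $\theta$ by a fixed multiple of
$r$. For small enough $w$, it is therefore $>0$ on the generators in
$\Lambda_2$, and $\theta'(\mu_i+e)\ge\theta'(\mu_i)+x>0$.
\end{proof}

\section{Adjoining Partial Isometries}\label{adj}

In this section we show that obstructions survive three universal
constructions. Let $A$ be unital. Let $B=A\langle x\rangle$ be the universal
unital $C^*$-algebra generated by a unital image of $A$ and an element $x$
subject to one of the following relations.
\begin{enumerate}
\item[(I)] $x^*x=q$ and $xx^*\le p$, for given projections $p,q\in A$.
\item[(U)] $x$ is unitary and $xk=ck$, where $k=(|a|-\delta)_+$ and
$c=a\max(|a|,\delta)^{-1}$, for given $a\in A$ and $\delta>0$.
\item[(S)] As in (U), with $a=a^*$ and $x=x^*$.
\end{enumerate}
In cases (U) and (S), $x(k+\delta)$ is invertible and within $2\delta$ of
$a$, and in case (S) it is self-adjoint. In case (I), put $h=[p]-[q]$ and
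$r=p-xx^*$. A representation $\psi$ of $A$ always extends to $B$ in cases (U)
and (S), and extends in case (I) if $\psi(h)\ge0$.

We assume given a representation $\chi$ of $B$ and a unit vector
$e\in\HH_\chi$. In case (I) we require $\chi(r)e=e$. In the other cases we
require $\chi(a)e=0$, and in case (S) also $\chi(x)e=e$.

Let $\pi:A\to D$ be unital. Call a contraction $y\in D$ a \emph{weak
solution} if $y\in\pi(p)D\pi(q)$ in case (I), and if $y\pi(k)=\pi(ck)$ in the
other cases, with $y=y^*$ in case (S). Weak solutions form a convex set.
Each one extends $\pi\oplus(\chi\otimes1)$, acting on
$D\oplus(\HH_\chi\otimes D)$, to a $*$-homomorphism $\Delta(\pi,y)$ of $B$. In
case (I), send $x$ to
\[
\begin{pmatrix}y&0\\ e\otimes(\pi(q)-y^*y)^{1/2}&\chi(x)\otimes1\end{pmatrix}.
\]
In cases (U) and (S), send $x$ to $(1\oplus(\chi(x)\otimes1))T(y)$. Here
$T(y)$ is the identity on $e^\perp\otimes D$, and on $D\oplus(e\otimes D)$ it
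is, respectively,
\[
\begin{pmatrix}y&(1-yy^*)^{1/2}\\-(1-y^*y)^{1/2}&y^*\end{pmatrix},\qquad
\begin{pmatrix}y&(1-y^2)^{1/2}\\(1-y^2)^{1/2}&-y\end{pmatrix}.
\]
The relation holds because $(1-y^*y)\pi(k)=0$ and $\chi(k)e=0$.

\begin{lem}\label{retract}
\begin{enumerate}[(i)]
\item Some $\rho:B\to M_l(A)$ restricts to $\id\oplus(\chi\otimes1)$ on $A$.
\item Let $\beta:B\to D$ be unital and virtually finite on $A$. In case (U),
assume that $\beta(x)$ is connected to $1$ through unitaries. Then $\beta$ is
virtually finite.
\end{enumerate}
\end{lem}
\begin{proof}
Take $\rho=\Delta(\id,c)$, with $c=0$ in case (I). The segment from
$\beta(c)$ to $\beta(x)$ gives a homotopy from the virtually finite map
$\beta|_A\circ\rho$ to $\Delta(\beta|_A,\beta(x))=\beta\oplus\tau$. In cases (I)
and (S), $\tau$ has finite-dimensional range. In case (U), a path from
$\beta(x)$ to $1$ deforms $\tau$ to $\chi\otimes1$.
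\end{proof}

\begin{prop}\label{invert}
In cases (U) and (S), let $\omega$ obstruct $b\in\K_0(A)$, and suppose that
$\psi_j(a)$ is invertible for each hole type. Then $b$ is obstructed by a
family $\omega'$ for $B$. In case (U), the image of $x$ in $D_{\omega'}$ can be
taken to be connected to $1$.
\end{prop}
\begin{proof}
If $\chi(b)<0$, use $\chi$. So assume $\chi(b)\ge0$. Choose
$\delta'\in(0,\delta]$ with $|\psi_j(a)|\ge\delta'$ for all $j$. Extend each
$\psi_j$ to $B$ by polar decomposition, and embed $V$ in $\CC^n$.

In case (S), apply Lemma \ref{tri} to $\pi(a)$ and $\delta'$, and put
$y=\max(-1,\min(1,2J))$. On $\{|\pi^{(N)}(a)|\ge\delta'\}$ this is the sign of
$\pi^{(N)}(a)$. So $y$ is a weak solution, and the holes of $\omega^{(N)}$ are
holes of $\Delta(\pi^{(N)},y)$. Since $y=\pm1$ on $\{\pm J\ge\frac12\}$, the two
maps $1\otimes f(\pm J)$ into $\HH_\chi\otimes V^{(N)}$ are further holes. Their
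types agree with $\chi$, except that $xe=\mp e$. By \eqref{split} and Lemma
\ref{nu}, we get $\nu_{\omega'}(b)\ge N-n\chi(b)$. Take $N$ large.

In case (U), put $y=a\max(|a|,\delta')^{-1}$. Let $A$ act on
$V^{(N)}\oplus(\HH_\chi\otimes\CC^n)$. Let $T_i$ be $T(\pi(y))$ on
$V_i\oplus(\HH_\chi\otimes V_i)$, where $V_i\subset\CC^n$ is the $i$th copy of
$V$, and the identity on the complement. Send $x$ to
\[
(1\oplus(\chi(x)\otimes1))\,T_1T_2\cdots T_N .
\]
This unitary agrees with $\pi(y)$ on every vector of $V_i$ on which $\pi(y)$
is isometric. So it satisfies (U), and the holes of $\omega^{(N)}$ are holes
for $B$. Again $\nu_{\omega'}(b)\ge N-n\chi(b)$.

Finally, choose an exponential unitary in $A$ which agrees with $y$ in every
$\psi_j$. Through it, join $y$ to $1$ by contractions which are unitary in
every $\psi_j$. Along this path $T_1\cdots T_N$ stays in $D_{\omega'}$ and ends
at $1$. Then join $\chi(x)$ to $1$.
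\end{proof}

\begin{prop}\label{compare}
In case (I), let $g\in\K_0(A)$, and suppose that $g-lh$ is obstructed for $A$
for every $l\ge0$. Then $g$ is obstructed for $B$.
\end{prop}
\begin{proof}
For large $l$, the representation $\chi$ obstructs $g-lh$. By downward
induction we may assume that $g-h$ is obstructed for $B$. Suppose that $g$ is
not. We shall construct a family for $B$ with $\nu(g)\ge0$ in which $r$ has a
section avoiding the holes. Many copies of it leave room to solve (I) on a
family for $A$ which obstructs $g$.

\emph{Step 1.} By Lemma \ref{sharp}(i) there is a sharp family $\omega$ for
$B$, of width $n$, with
\[
\nu_\omega(g-h)>\ell:=n\sum_j\psi_j(h).
\]
Put $R=\pi(r)V$. Let $t_j$ be the restriction of $\tilde s_j$ to
$\psi_j(r)\HH_{\psi_j}\otimes W_j$. Define maps on $R$ by
\begin{align*}
Q&=1-\sum_j t_j\big(1\otimes f(J_j+\tfrac12)\big)t_j^*:R\to R,\\
\Theta_1&=\big((1\otimes(J_j-1)_+)t_j^*\big)_j:R\to L_h,\\
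\Theta_2&=\big((1\otimes\gamma_j)t_j^*\big)_j:R\to\CC^\ell .
\end{align*}
The kernel of $Q$ is the sum of the spaces
$t_j(\psi_j(r)\HH_{\psi_j}\otimes\{J_j\ge\frac12\})$. Hence the range of $Q$ is
orthogonal to the ranges of all the $s_j$, and $Q,\Theta_1,\Theta_2$ have no
common kernel. Choose $\varepsilon>0$ such that $|Q\xi|>\varepsilon$ for all
unit vectors $\xi$ with $\Theta_1\xi=0$ and $\Theta_2\xi=0$.

Consider the following compact space over $Y$:
\[
\Sigma=\{(\xi,\eta,w)\in DR\times_YL_g\times\CC:\
|\eta|^2+|w|^2=1,\ w=0\text{ if }|Q\xi|<\varepsilon\}.
\]
Let $\TT$ act by scalars on $\xi$ and $\eta$, and trivially on $w$. As $g$ is
unobstructed, $P=P_{\pi_*g}$ is a polynomial. We claim that $P\ne0$ in
$H_\TT^*(\Sigma)$.

Cover the sphere $S(L_{g-h}\oplus R)$, with points $(\zeta,\xi)$, by the two
invariant open sets on which
\[
\Theta_2\xi\ne0,\qquad\text{respectively}\qquad
v:=\big(\zeta,\Theta_1\xi,(|Q\xi|-\varepsilon)_+\big)\ne0 .
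\]
On the first, $t^\ell$ vanishes. Since $L_g=L_{g-h}\oplus L_h$, the second maps
equivariantly to $\Sigma$ by $(\xi,v/|v|)$. If $P$ vanished on $\Sigma$, we
would get $t^\ell P\in I(L_{g-h}\oplus R)$. By Lemma \ref{nu}(iii) this means
$\nu_\omega(g-h)\le\ell$. The claim follows.

\emph{Step 2.} Choose $m$ so large that $P$ remains non-zero on
$\Sigma_m=(\Sigma\times S^{2m+1})/\TT$. Put $X=(DR\times S^{2m+1})/\TT$, and let
$\lambda$ be the line bundle over $X$ associated with the standard character.
The bundle $R\otimes\lambda$ has a tautological section $\xi$. Let
$Z\subset X\times\CC$ be the linear space which is $\CC$ where
$|Q\xi|\ge\varepsilon$ and $0$ elsewhere. Then
\begin{equation}\label{zero}
\nu\big(\pi_*g\otimes\lambda+1,\ (L_g\otimes\lambda)\oplus Z\big)\ge0 .
\end{equation}
Otherwise $P(t+c_1(\lambda))$ would vanish in the equivariant cohomology of
the sphere of $(L_g\otimes\lambda)\oplus Z$. This sphere is $\Sigma_m$, and
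putting $t=0$ would contradict the choice of $m$.

Let $d=\chi(g)\ge0$. Over $X^d$, take the external sum of $d$ copies of
$\omega\otimes\lambda$ and add the constant representation $\chi$. Put
$\mu=\max_i|Q\xi_i|$, with $\mu=0$ if $d=0$. Give the last summand the hole
$(\chi,\CC,f(\mu/\varepsilon))$, and call the resulting family $\omega_1$. The
new hole contributes $\CC^d$ to $L_g$ wherever some $|Q\xi_i|\ge\varepsilon$.
This contribution contains the external sum of $d$ copies of $Z$. So
\eqref{zero} and Lemma \ref{nu} give $\nu_{\omega_1}(g)\ge0$. Moreover,
\[
\big(Q\xi_1,\dots,Q\xi_d,(\varepsilon/2-\mu)_+e\big)
\]
is a nowhere vanishing section of the range of $r$, orthogonal to the ranges
of all holes of $\omega_1$.

\emph{Step 3.} Apply Lemma \ref{sharp}(ii) with a large multiple of $\chi$.
We get a family $\omega_0$ for $A$, on a bundle $V_0\subset\CC^N$, which
obstructs $g$ and whose holes $(\psi_j,W_j,s_j)$ satisfy $\psi_j(h)\ge0$.
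Extend these $\psi_j$ to $B$, and put
\[
y=\sum_js_j\big(\psi_j(x)\otimes\max(d_j,\tfrac12)^{-1}\big)s_j^* .
\]
This is a weak solution. Replace $s_j$ by $s_j(1\otimes f(d_j))$, which does
not change $\nu_{\omega_0}(g)$. The new $s_j$ intertwine $\psi_j(x)$ with $y$,
and $\psi_j(x)^*$ with $y^*$.

Form the external sum of $\omega_0$ and $\omega_1^{(N)}$. The $N$ sections
from Step 2 give an isometry $\iota$ from $V_0$ into the range of
$\pi_1^{(N)}(r)$, with image orthogonal to all holes. Sending $x$ to
\[
\begin{pmatrix}y&0\\ \iota(\pi_0(q)-y^*y)^{1/2}&\pi_1^{(N)}(x)\end{pmatrix}
\]
solves (I). The lower left entry and its adjoint vanish on the ranges of the
holes. So we have a family for $B$ with
$\nu(g)=\nu_{\omega_0}(g)+N\nu_{\omega_1}(g)>0$, a contradiction.
\end{proof}

\section{Torsion Free Groups}
\subsection{A Local Property}
In this section $G$ is a countable, torsion free, non-cyclic simple Riesz
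group.

\begin{defn}
Let $A$ be a building block. A homomorphism $\theta:\K_0(A)\to G$ is
\emph{admissible} if there are a unital virtually finite map $\alpha:A\to D$
and representations $\chi_1,\dots,\chi_m$ of $D$ with the following property.
Put
\[
C=\{b:\chi_i(\alpha_*b)\ge0\text{ for all }i\},\qquad
\FF=\{b\in C\setminus\{0\}:\theta(b)\not>0\}.
\]
Then $\FF$ is finite, and $\alpha_*b$ is obstructed for each $b\in\FF$.

An \emph{enlargement} of $(A,\theta)$ is a $*$-homomorphism $\phi:A\to A'$ to
a building block, not necessarily unital, together with an admissible
$\theta'$. We require that $\theta'\phi_*=\theta$ and that $\phi$ be an
isomorphism on $\K_1$.
\end{defn}

If $\theta$ is admissible, then $\alpha_*b$ is obstructed for every $b\ne0$
with $\theta(b)\not>0$. In particular, $\theta[p]>0$ for every non-zero
projection $p$ over $A$. Also, $C$ contains no $b\ne0$ with $\theta(b)\le0$,
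since all positive multiples of $b$ would lie in $\FF$. Admissibility passes
to $M_l(A)$.

\begin{prop}\label{local}
Let $\theta$ be admissible.
\begin{enumerate}[(i)]
\item If $p,q\in A$ are projections with $\theta[q]<\theta[p]$, there is an
enlargement with $\phi(q)\precsim\phi(p)$.
\item If $a\in A$ and $\varepsilon>0$, there is an enlargement in which
$\phi(a)$ is within $\varepsilon$ of an invertible element of
$\phi(1)A'\phi(1)$, self-adjoint if $a$ is.
\end{enumerate}
\end{prop}
\begin{proof}
We form $B=A\langle x\rangle$, which maps to the corresponding algebra
$D\langle x\rangle$. We first find finitely many representations $\chi'_j$ of
$B$ such that
\[
\FF'=\{b\in\K_0(A)\setminus\{0\}:\chi_j'(b)\ge0\text{ for all }j,\
\theta(b)\not>0\}
\]
is finite and each of its elements is obstructed for $D\langle x\rangle$.

For (i), use relation (I). As $-h\notin C$, some $\chi_i$ gives $h$ positive
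rank, and this supplies $\chi$ and $e$. The direct sums of the $\chi_i$ which
give $h$ non-negative rank form a finitely generated monoid. Let the
$\chi_j'$ extend its generators. By duality of polyhedral cones,
$C'=\{b:\chi_j'(b)\ge0\text{ for all }j\}$ lies in the rational cone spanned by
$C$ and $h$. So the non-zero generators $b_i$ of $C'$ satisfy
$\theta(nb_i)\ge w$ for some $n\ge1$ and $w>0$. Each element of $C'$ has the
form $\sum q_inb_i+b'$ with $q_i\ge0$ and $b'$ in a finite set. Hence $\FF'$ is
finite. If $b\in\FF'$ and $l\ge0$, then $b-lh\ne0$ and $\theta(b-lh)\not>0$. So
Proposition \ref{compare} applies to $\alpha_*b$.

For (ii), fix an obstructing family for each element of $\FF$. After adding
a small real scalar, $a$ is invertible in all their hole types. If $a$ is now
invertible we are done. Otherwise $\chi(a)$ has a kernel for some
representation $\chi$ of the subhomogeneous algebra $A$. Replace $\alpha$ by
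$(\alpha,\chi):A\to D\oplus\End(\HH_\chi)$. Use relation (U) or (S) with small
$\delta$, and let the $\chi_j'$ extend the $\chi_j$. Then $\FF'=\FF$, and
Proposition \ref{invert} applies.

In either case, let $D_1$ be the direct sum of $\End(\HH_\chi)$ and the algebras
$D_\omega$ of the finitely many families obtained. The map $\beta:B\to D_1$
factors on $A$ through $\alpha$, so it is virtually finite by Lemma
\ref{retract}(ii). Choose $\kappa:A\to M_l(E)$ inducing an isomorphism on
$\K_1$, and finitely many representations $\psi$ whose ranks generate
$\operatorname{Hom}(\K_0(A),\ZZ)$. With $\rho$ as in Lemma \ref{retract}(i),
apply Lemma \ref{torus} to $\beta$, the map $\kappa\rho$, and the
representations $\chi_j'$, $\chi$, and $\psi\rho$. The resulting map
$\phi:A\to B\to A'$ is an isomorphism on $\K_1$, and the image of $x$ gives
what (i) or (ii) asks for.

It remains to construct $\theta'$. Identify $\K_0(A')$ with
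$\K_0(F')=\ZZ^n$. On $A$ we have $\psi\rho=\psi\oplus\chi^{\oplus\dim\psi}$. So
every functional on $\K_0(A)$ factors through $\phi_*$, which therefore embeds
$\K_0(A)$ as a direct summand. For $K\ge1$, set
\[
M=\{b\ne0:\alpha'_*b\text{ is unobstructed}\}\cup\{b\in\NN^n:\|b\|_1\ge K\}.
\]
By Lemma \ref{monoid}, this is a cofinite subsemigroup of
$\NN^n\setminus\{0\}$, hence finitely generated. For large $K$ it misses
$\phi_*\FF'$. As the $\chi_j'$ factor through $F'$, it follows that $\theta>0$
on $M\cap\K_0(A)$. Proposition \ref{extend} gives an extension $\theta'$ with
$\theta'>0$ on $M$. It is admissible, by means of $\alpha'$ and the irreducible
representations of $F'$.
\end{proof}

\subsection{The Range Result}

\begin{lem}\label{hitkill}
Let $\theta$ be admissible.
\begin{enumerate}[(i)]
\item For $w>0$, the map $(b,n)\mapsto\theta(b)+nw$ is admissible on
$A\oplus\CC$.
\item For $z\in\ker\theta$, there is an enlargement with $\phi_*z=0$.
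\end{enumerate}
\end{lem}
\begin{proof}
(i) Use the cone $C\times\NN$. The exceptional pairs $(b,n)$ have $b\in\FF$.
They are finite in number since $w$ is an order unit, and they are obstructed
through the first summand.

(ii) Since $G$ is torsion free, we may assume that $z$ is primitive. The ranks
of $z$ form a semigroup generating $\ZZ$. They take both signs, as
$\pm z\notin C$. So there are representations $\psi_\pm$ with
$\psi_\pm(z)=\pm1$. For small $w>0$, the map
\[
\theta_1(b)=\theta(b)-(\psi_+(b)+\psi_-(b))w
\]
is still $>0$ on the finitely generated semigroup $C\setminus(\FF\cup\{0\})$,
so it is admissible. Extend it to $A\oplus\CC$ as in (i). The class $(z,1)$ has
value $w>0$. By Proposition \ref{local}(i), applied to a matrix algebra, there
is an enlargement $\phi_1:A\oplus\CC\to A_1$ in which $(z,1)$ becomes the class
of a projection $r$. Define
\[
\phi=\phi_1|_A\oplus\big(\psi_+\otimes\phi_1(0,1)\big)\oplus(\psi_-\otimes r):
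A\to M_l(A_1).
\]
Then $\phi_*b$ is the image of $(b,0)+\psi_+(b)(0,1)+\psi_-(b)(z,1)$. This
class has value $\theta(b)$, and it vanishes for $b=z$. The last two summands
of $\phi$ do not affect $\K_1$.
\end{proof}

\begin{thm}\label{ash}
Let $G$ be a countable, torsion free, non-cyclic simple Riesz group, let
$u>0$, and let $G_1$ be a countable abelian group. Then $(G,G^+,u,G_1)$ is the
invariant of a simple, separable, unital ASH algebra of real rank zero and
stable rank one.
\end{thm}
\begin{proof}
Start with $A_1=E$ and $\theta_1[1]=u$. This is admissible by means of a
character. Construct successive enlargements $(A_i,\theta_i)$, using a diagonal
enumeration so that each of the following tasks is eventually carried out.
\begin{itemize}
\item For each $w>0$, provide a projection with value $w$.
\item For each $i$, send each element of $\ker\theta_i$ to zero.
\item For each $i$ and $n$, apply Proposition \ref{local}(ii) with
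$\varepsilon=1/n$ to the image of each member of a countable dense subset of the
unitization of $A_i$, and of its self-adjoint part. The adjoined unit is sent
to the unit of the current algebra.
\end{itemize}
The limit $A_\infty$ has real rank zero, stable rank one, and
$\K_1(A_\infty)=G_1$. The induced map $\K_0(A_\infty)\to G$ is injective and maps
the positive cone onto $G^+$. By cancellation every non-zero projection is
full, so $A_\infty$ is simple. Cut down by the image of $1_E$.
\end{proof}

\section{The general case}\label{gen}

To create torsion we divide $\K_0$ by classes which the order does not see.
The construction reverses Putnam's orbit breaking (\cite{put}), and the
approximation arguments are modelled on those for large subalgebras
(\cite{ap}). Representations may now be infinite-dimensional. Let
$\mathcal C$ be the class of simple, separable, unital, nuclear,
infinite-dimensional $C^*$-algebras of real rank zero and stable rank one which
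satisfy the UCT.

\begin{prop}\label{glue}
Let $A\in\mathcal C$, and let $z\in\K_0(A)$ have infinite order and satisfy
$w\pm z>0$ for all $w>0$. There is a unital inclusion $A\subset A'$ with
$A'\in\mathcal C$ which is an isomorphism on $\K_1$ and identifies $\K_0(A')$
with $\K_0(A)/\ZZ z$ in the quotient order.
\end{prop}
\begin{proof}
\emph{Construction.} Choose inequivalent pure states $\varphi_1,\varphi_2$ and
orthogonal projections $p_0,q_0$ with $\varphi_1(p_0)=\varphi_2(q_0)=1$ and
$p_0+q_0\ne1$. We continue these to decreasing sequences of projections with
$\varphi_1(p_n)=\varphi_2(q_n)=1$ and $[p_n]-[q_n]=z$ for $n\ge1$, such that
\[
\|p_nap_n-\varphi_1(a)p_n\|\to0,\qquad\|q_naq_n-\varphi_2(a)q_n\|\to0
\qquad(a\in A).
\]
We also arrange that any fixed multiple of $[p_n]+[q_n]$ is eventually below any
given $w>0$. For the inductive step, excision (\cite{aap}) and real rank zero
give non-zero $p'\le p_n$ and $q'\le q_n$ satisfying the next estimates. Take
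subprojections of classes $w+z$ and $w$, with $w>0$ small. By Kadison
transitivity, these can be conjugated within $p'Ap'$ and $q'Aq'$ so that the
states take the value $1$ on them.

By cancellation there are partial isometries $v_n\in A$ from $p_n-p_{n+1}$ to
$q_n-q_{n+1}$ for $n\ge1$. Let $A'$ be the universal unital $C^*$-algebra
generated by $A$ and an element $v$ with
\[
v^*v=p_1,\qquad vv^*=q_1,\qquad v(p_n-p_{n+1})=v_n .
\]
Note that $v(1-p_n)=(1-q_n)v\in A$. Let $\HH$ be the sum of the two GNS spaces,
with cyclic vectors $\xi_1,\xi_2$. On $\HH$, the $p_n$ and $q_n$ decrease to the
projections onto $\CC\xi_1$ and $\CC\xi_2$. Sending $v$ to $\sum v_n$ plus the
rank one operator $\xi_1\mapsto\xi_2$ defines an irreducible representation
$\Pi$ of $A'$.

\emph{Excision.} For $a\in A$ and each $m$ we have
$\limsup_n\|q_nap_n\|^2\le\varphi_1(a^*q_ma)$, so $\|q_nap_n\|\to0$. Hence
\[
\Phi(a\xi_1+b\xi_2)=(ap_n+bvp_n)_n\qquad(a,b\in A)
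\]
defines an isometry $\HH\to\ell^\infty(A')/c_0(A')$ with
$\Phi(\eta)^*\Phi(\xi)=\langle\xi,\eta\rangle(p_n)_n$. It intertwines the actions
of $A$. It intertwines $v$ on $\xi_1$ and on each $(1-p_n)\HH$, hence everywhere,
and similarly $v^*$. Therefore
\begin{equation}\label{exc}
\|p_nxp_n-\langle\Pi(x)\xi_1,\xi_1\rangle p_n\|\to0\qquad(x\in A').
\end{equation}

\emph{Approximation.} Let $x$ be a $*$-polynomial in $v$ over $A$. Replacing $v$
by $v(1-p_n)$ gives $a_n\in A$. By telescoping, $x-a_n$ is a sum of a fixed number
of terms $y_{i,n}e_{i,n}b_{i,n}$. Here the $y_{i,n}$ are bounded,
$e_{i,n}\in\{p_n,q_n\}$, and $b_{i,n}\in A$ comes from a fixed monomial by the same
replacement. So for a constant $K$,
\begin{equation}\label{dom}
(x-a_n)^*(x-a_n)\le d_n:=K\sum_ib_{i,n}^*e_{i,n}b_{i,n}\in A .
\end{equation}
Let $d_n'$ be the corresponding element for $x^*$. For a projection $g\in A$, the
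hereditary subalgebra of $A$ generated by $g(d_n+d_n')g$ has an approximate unit
of projections. Their classes are bounded by a fixed multiple of $[p_n]+[q_n]$.
The same argument applies to finitely many $x$ at once, and gives:
\begin{itemize}
\item[($*$)] For $w>0$, any finite subset of $gA'g$ can be approximated arbitrarily
well from $gAg+eA'e$, for projections $e\le g$ in $A$ with $[e]<w$.
\end{itemize}

\emph{Nuclearity and simplicity.} By \eqref{exc}, every representation of $A'$ is
the sum of a multiple of $\Pi$ and a representation $\rho$ with $\rho(p_n)\to0$
strongly. For the latter, $\rho(A')''=\rho(A)''$. So $(A')^{**}$ is injective and
$A'$ is nuclear.

For such $\rho$ we have $\rho(a_n)\to\rho(x)$ and $\rho(d_n)\to0$ strongly. Since
$\Pi$ is faithful on $A$, \eqref{dom} gives
\[
a_n^*a_n\le(1+\varepsilon)\|\Pi(x)\|^2+(1+\varepsilon^{-1})d_n
\]
in $A$, for every $\varepsilon>0$. Hence $\|\rho(x)\|\le\|\Pi(x)\|$, and $\Pi$ is
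faithful. No $p_n$ lies in a proper ideal of $A'$, so by \eqref{exc} every proper
ideal lies in $\ker\Pi$. Thus $A'$ is simple. A tracial state on $A$ extends to
$A'$, because $\sum v_n$ satisfies the relations in its GNS closure. So $A'$ is
finite.

\emph{$\K$-theory and the UCT.} The algebra $A'$ is the inductive limit of the full
amalgamated products $B_n=A*_{\CC^3}(M_2\oplus\CC)$. Here $\CC^3$ is spanned by
$p_n,q_n,1$, and the off-diagonal matrix unit corresponds to $vp_n$. The suspension
of $B_n$ is KK-equivalent to the mapping cone of $\CC^3\to A\oplus M_2\oplus\CC$
(\cite[Theorem 4.1]{fg}; see also \cite{th}). The resulting exact sequence gives
$\K_0(B_n)=\K_0(A)/\ZZ z$ and $\K_1(B_n)=\K_1(A)$. The same then holds for $A'$.

If $D$ is separable with $\K_*(D)=0$, then the E-theory groups $\mathrm E_*(B_n,D)$
vanish, as the mapping cone is nuclear and satisfies the UCT. The Milnor sequence
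(\cite[Chapter 7]{ght}) and nuclearity give $\mathrm{KK}(A',D)=\mathrm E(A',D)=0$.
This vanishing for all such $D$ is equivalent to the UCT (\cite[\S23.10]{bl}).

\emph{The ranks.} Let $x\in A'$ be non-invertible. By finiteness, neither $x^*x$ nor
$xx^*$ is invertible. Kadison transitivity and \eqref{exc} give unitaries $U,U'$ and
an $m$ for which $xUp_m$ and $p_mU'^*x$ are as small as we like. If $x=x^*$ we can
take $U'=U$. So it suffices to approximate $x\in gA'g$, where $g=1-p_m$, by
invertibles of $A'$, self-adjoint if $x$ is.

By ($*$), assume $x\in gAg+eA'e$ with $[e]<[p_m]$. The compression of $x$ to $g-e$
lies in $A$, so after a perturbation it is invertible. Let $S\in eA'e$ be its Schur
complement. Identify $e$ with a subprojection $e'$ of $p_m$. In the corner of $e+e'$,
the element $S\oplus0$ is the limit as $\delta\downarrow0$ of the invertible elements
\[
\begin{pmatrix}S&\delta\\ \delta&-\delta S^*\end{pmatrix}.
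\]
Make the same perturbation of $x$, and add $\delta(p_m-e')$. The result is invertible,
and every step can preserve self-adjointness. So $A'\in\mathcal C$.

\emph{The order.} Suppose that $b\in\K_0(A)$ maps to the class of a non-zero
projection over $A'$. By transitivity and \eqref{exc}, applied to a non-zero diagonal
entry, some $p_n$ is subequivalent to that projection. Write $b-[p_n]=[Q]-[P]$ with
projections $P,Q\in M_l(A)$. By cancellation, $P=x^*Qx$ for some $x\in M_l(A')$.

Apply ($*$) to the entries of $x$, with $l[e]<[p_n]$, and put $\bar e=e\otimes1_l$.
We obtain $a\in M_l(A)$ with $\|(1-\bar e)P(1-\bar e)-a^*Qa\|<\frac14$. Then
$P\le2a^*Qa+2\bar e+\frac12$, so $P\precsim Q\oplus\bar e$ over $A$. Hence
$b\ge[p_n]-l[e]>0$.
\end{proof}

\begin{thm}\label{main}
Let $(G,G^+,u)$ be a countable ordered abelian group with order unit $u\ne0$, and let
$G_1$ be a countable abelian group. The following are equivalent:
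\begin{enumerate}[(i)]
\item $G$ is a non-cyclic simple Riesz group;
\item $(G,G^+,u,G_1)\cong(\K_0(A),\K_0(A)^+,[1],\K_1(A))$ for a simple, separable,
unital, infinite-dimensional $C^*$-algebra $A$ of real rank zero and stable rank one;
\item the same holds with $A$ nuclear and satisfying the UCT.
\end{enumerate}
\end{thm}
\begin{proof}
The implication (iii)$\Rightarrow$(ii) is trivial. For (ii)$\Rightarrow$(i), use
cancellation, Zhang's Riesz decomposition theorem (\cite{zh1}), and the absence of
minimal projections.

Assume (i). Choose a surjection onto $G$ from a countable free abelian group
$\widetilde G$. Declare $x>0$ in $\widetilde G$ when its image is $>0$. By strict
interpolation in $G$, this is a non-cyclic simple Riesz group. Theorem \ref{ash}
realizes $\widetilde G$, a lift of $u$, and $G_1$ by an ASH algebra $A_0\in\mathcal C$.
The kernel of $\widetilde G\to G$ has a finite or countable basis $z_1,z_2,\dots$.
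Proposition \ref{glue} gives $A_0\subset A_1\subset\cdots$ in $\mathcal C$ with
$\K_1(A_n)=G_1$ and
\[
\K_0(A_n)=\widetilde G/\langle z_1,\dots,z_n\rangle,
\]
again ordered strictly from $G$. The inductive limit is the required algebra.
\end{proof}

We do not know whether $A$ can always be chosen to be ASH when $G$ has torsion.

\section{The examples of R\o rdam and Pardo}

Perforated simple Riesz groups of rank one were found by R\o rdam and Pardo. In
\cite{opp}, Ortus, Pardo, and Perera construct further examples and ask whether these
are the $\K_0$-groups of simple, separable, non-unital $C^*$-algebras of real rank zero
and stable rank one. Stabilizing the algebras of Theorem \ref{ash} shows that they are.
A short construction of this kind indicates how many algebras arise.

\begin{prop}
There are continuum many simple, separable, unital ASH algebras $A$ of real rank zero
and stable rank one, no two stably isomorphic, with
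$A\otimes\mathcal Z\cong M_{2^\infty}$.
\end{prop}
\begin{proof}
Let $M$ be a finitely generated semigroup of positive dyadic rationals, generating a
group $\Lambda\supset\ZZ$. It contains all large elements of $\Lambda$. We enlarge $M$ in
two ways, using a dyadic rational $z$ of large order modulo $\Lambda$.

First, given $x_1,x_2,y_1,y_2\in\Lambda$ with all $y_j-x_i\in M$, take $z$ in the middle
third of $(\max x_i,\min y_j)$ and adjoin all $z-x_i$ and $y_j-z$. Second, take
$z\in(\frac12,1)$ and adjoin either $z$ or $z+1$. With the latter choice, $z$ belongs to
the new group but not to the new semigroup. In each case the new semigroup meets
$\Lambda$ in $M$. Indeed, in a sum of generators which lies in $\Lambda$, either the
terms involving $z$ pair off to elements of $M$, or there are so many of them that the
sum is large.

Start from $\{2,3,4,\dots\}$ and alternate the two steps, so that every interpolation
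problem is eventually treated. The choices in the second step yield continuum many
simple Riesz orders on $\ZZ[\frac12]$. This group has countably many automorphisms, so
there are continuum many isomorphism types. Realize them by Theorem \ref{ash} with
$G_1=0$. Each resulting algebra $A$ has a unique trace, so $A\otimes\mathcal Z$ has the
Elliott invariant of $M_{2^\infty}$. The classification of simple, separable, unital,
nuclear, $\mathcal Z$-stable $C^*$-algebras satisfying the UCT (see \cite{cgstw})
completes the proof.
\end{proof}

\end{document}
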